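\documentclass[12pt, a4paper, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}{Construction}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Homologically Minimal Geodesics]{Lengths of Homologically Minimal Geodesics on Closed Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic surface, closed geodesics, stable norm, cycle complex, train track.}
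\subjclass[2020]{57K20, 53C22, 37E35}

\begin{abstract}
A closed geodesic is called minimal if no cycle in its homology class is shorter. Massart and Parlier asked whether the number $N_X(L)$ of minimal geodesics of length $\le L$ on a closed surface $X$ always grows quadratically. We show that the answer is negative in every genus $g\ge 2$, and we find the order of growth for almost all hyperbolic surfaces. For every $X$ outside a closed subset of Teichm\"uller space of Hausdorff codimension one,
\[ N_X(L)\sim c\,L^{2k}, \]
where $c>0$ and $k$ is an integer between $1$ and $g$. Each of these values of $k$ occurs on a nonempty open set. The proof rests on a finiteness theorem: on such a surface the shortest representatives of all homology classes are described by finitely many train tracks, and they do not change when the metric is perturbed.
\end{abstract}

\maketitle

\section{Introduction}

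Let $S$ be a closed oriented surface of genus $g\ge2$, and let $X$ be a point of its Teichm\"uller space $\T_g$. An oriented closed geodesic on $X$ is \textit{minimal} if its homology class contains no shorter integral cycle, connected or not. Denote by $N_X(L)$ the number of minimal geodesics of length $\le L$. The purpose of this paper is to find the asymptotics of $N_X(L)$.

Several related counting functions are well studied. The number of all closed geodesics grows exponentially, even within one homology class \cite{PS}. The number of simple closed geodesics is asymptotic to $cL^{6g-6}$ by Mirzakhani's theorem \cite{Mirz}. Patsankov \cite{Pat} recently obtained polynomial lower bounds for the number of simple closed geodesics in a prescribed class.

Minimal geodesics are simple. On a once-punctured torus they are in bijection with the primitive homology classes, and McShane and Rivin \cite{MR} deduced that their number grows quadratically. In higher genus the shortest cycle in a class may be disconnected. Such cycles give flat pieces of the unit sphere of the \textit{stable norm} $\|\cdot\|_X$, which assigns to a class the length of its shortest representative \cite{Mas}. Counting lattice points therefore no longer counts geodesics.

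The function $N_X(L)$ was studied by Massart and Parlier \cite{MP}. They proved that it grows quadratically for hyperbolic surfaces whose handles are attached by long thin necks, and asked whether the growth is quadratic in general. Montealegre \cite{Mon} found subquadratic growth for certain singular flat metrics. We know of no earlier example of superquadratic growth.

Our first result describes the shortest representatives of all classes at once. The terminology is recalled in Section \ref{sec_prelim}.

\begin{theorem}\label{th_structure}
There is a closed set $\E_g\subset\T_g$ of Hausdorff dimension at most $6g-7$ such that the following holds for every $X\notin\E_g$.
\begin{enumerate}
\item Every class $x\in H_1(S,\R)$ contains exactly one shortest oriented measured lamination $\mu_X(x)$.
\item The space $H_1(S,\R)$ is a union of finitely many closed rational polyhedral cones of dimension $2g$. For each cone $C$ there is an oriented train track $\tau$ such that $H_1(\tau,\Z)\to H_1(S,\Z)$ is an isomorphism and $\tau$ carries $\mu_X(x)$ for all $x\in C$.
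\item We have $\mu_Y=\mu_X$ for all $Y$ close to $X$. In particular, the same curves are minimal on $X$ and on $Y$.
\end{enumerate}
\end{theorem}

Since $\dim\T_g=6g-6$, the complement of $\E_g$ is open, dense and of full measure. The main result of the paper is the following asymptotic formula.

\begin{theorem}\label{th_main}
For every $X\notin\E_g$ there are an integer $k(X)\in\{1,\dots,g\}$ and a constant $c(X)>0$ such that
\[ N_X(L)\sim c(X)\,L^{2k(X)}. \]
Moreover, $k(X)=1$ if and only if $H_1(S,\R)$ is a direct sum of planes $V_1,\dots,V_g$ such that $\|x_1+\dots+x_g\|_X=\|x_1\|_X+\dots+\|x_g\|_X$ for all $x_j\in V_j$.
\end{theorem}

There is no further restriction on the exponent.

\begin{theorem}\label{th_examples}
For each $k\in\{1,\dots,g\}$, the set of $X\notin\E_g$ with $k(X)=k$ is open and nonempty.
\end{theorem}

Thus the question of Massart and Parlier has a negative answer in every genus $g\ge2$. When $k(X)=g$, a positive proportion of all integral classes have a connected shortest representative.

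\begin{remark}
By Theorem \ref{th_examples}, the set $\E_g$ separates $\T_g$, so its dimension is exactly $6g-7$. For $X\in\E_g$ we prove only the elementary bounds of Proposition \ref{pr_bounds}.
\end{remark}

Let us explain the idea of the proof. The multicurves in a given class form the cycle complex of Bestvina, Bux and Margalit \cite{BBM}. It comes with two operations: $\mathrm{Surger}$ resolves crossings in accordance with the orientations, and $\mathrm{Drain}$ subtracts boundaries of subsurfaces. In \cite{Pat} these operations are used to compare lengths within one class, and they yield the convexity of length on the cycle complex of the twice-punctured torus.

We study the minimum of length, in all classes simultaneously. Surgery shortens a cycle, so all shortest cycles of a class lie in one cell of the complex. Inside a cell one moves by adding multiples of the boundaries of complementary regions, and the length changes at a rate equal to the \textit{signed perimeter} of the region. Unless a signed perimeter vanishes, the minimum is therefore a vertex, that is, a non-separating multicurve.

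To obtain a finiteness statement we need the same conclusion for the laminations that arise as limits of shortest cycles. This forces us to avoid uncountably many hypersurfaces in $\T_g$. It can be done because these hypersurfaces are indexed by a set of dimension zero. Compactness then gives finitely many non-separating train tracks, and on such a track a lamination is determined by its homology class. The count is thereby reduced to a theorem of Delecroix, Goujard, Zograf and Zorich on integer interval exchanges. The surfaces in Theorem \ref{th_examples} are analysed by cutting along a non-separating curve and twisting around it, a device also used in \cite{Pat}.

Several other ideas come from earlier work. Calibrated laminations belong to Aubry--Mather theory \cite{Ban}. On hyperbolic surfaces they are studied in \cite{DU} and in \cite{FLM}, where many examples are constructed. The signed perimeter is a sum of metric residues in the sense of \cite{CF}. Thurston \cite{Th} used the scarcity of geodesic laminations in a related genericity argument for stretch maps. The shortcut across a thin neck in Lemma \ref{le_collar} follows \cite{MP}.

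We write $f\ll h$ if $f(L)\le Mh(L)$ for some constant $M$ and all large $L$.

The paper is organized as follows. Section \ref{sec_prelim} contains background on the stable norm, train tracks, calibrations and collars. Theorem \ref{th_structure} is proved in Section \ref{sec_general}, Theorem \ref{th_main} in Section \ref{sec_count}, and Theorem \ref{th_examples} in Section \ref{sec_examples}.

\section{Preliminaries}\label{sec_prelim}

We denote the geometric and algebraic intersection numbers by $i$ and $\hat i$, and the length of $\gamma$ on $X$ by $\ell_\gamma(X)$ or $\ell_\gamma$. Points of $\T_g$ near a given one are always represented by a smooth family of metrics on $S$. Their unit tangent bundles are identified with the bundle of directions.

\subsection{Cycles and the stable norm}

An \textit{oriented multicurve} is a sum of pairwise disjoint oriented simple closed geodesics with positive integer weights. The next lemma is well known \cite{MR,Mas}.

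\begin{lemma}\label{le_norm}
Every $x\in H_1(S,\Z)$ contains a shortest integral cycle, and every such cycle is an oriented multicurve. Its length extends to a norm $\|x\|_X$ on $H_1(S,\R)$, which is continuous in $(X,x)$.
\end{lemma}
\begin{proof}
It suffices to consider sums of closed geodesics, and only finitely many of these have length below a given bound. Opposite copies of a geodesic can be cancelled. At a transverse crossing we can apply $\mathrm{Surger}$ and round the corners, which keeps the class and decreases the length. This proves the first assertion.

Take a multicurve in the class $nx$ and replace its weights by parallel copies. Its intersection number with every closed curve is divisible by $n$. Hence the complementary regions can be labelled by $\Z/n\Z$ so that the label increases by one across each curve. For each $j$, the curves between the labels $j$ and $j+1$ form a cycle. These $n$ cycles are homologous, so each has class $x$. Thus the minimal length is homogeneous. It is clearly subadditive, and integrating closed $1$-forms bounds it below by a norm. So it extends to a norm. Continuity holds because nearby metrics are bi-Lipschitz with constant close to $1$.
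\end{proof}

\subsection{Laminations and train tracks}

An \textit{oriented lamination} is a compact subset of the unit tangent bundle that is invariant under the geodesic flow and projects injectively to $X$. We use the same letter for its projection. An \textit{oriented measured lamination} $\mu$ is a finite flow-invariant measure supported on such a set. Its mass is its length $\ell_\mu$, and integration of closed $1$-forms defines its class $[\mu]\in H_1(S,\R)$.

A train track $\tau$ is \textit{oriented} if its branches are oriented consistently at the switches. We take the switches to be trivalent unless stated otherwise. Weights $w$ on $\tau$ are the same as nonnegative $1$-cycles, and they determine an oriented measured lamination $\mu_\tau(w)$ of class $[w]$. We use the following standard facts \cite{PH}.
\begin{itemize}
\item The measured laminations carried by $\tau$ are exactly the $\mu_\tau(w)$, and integer weights correspond to multicurves.
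\item The length of $\mu_\tau(w)$ is continuous in $(X,w)$.
\item For a simple closed curve $\delta$, the function $w\mapsto i(\mu_\tau(w),\delta)$ is piecewise linear, with finitely many rational pieces. Finitely many curves $\delta$ suffice to distinguish all unoriented measured laminations.
\end{itemize}
A lamination or a track is \textit{non-separating} if its complement in $S$ is connected.

\begin{lemma}\label{le_dual}
If an oriented track $\tau$ is non-separating, then $H_1(\tau,\Z)$ maps isomorphically onto a direct summand of $H_1(S,\Z)$.
\end{lemma}
\begin{proof}
For each branch $b$ there is a closed curve $b^*$ that crosses $b$ once positively and does not meet $\tau$ elsewhere. Every cycle $w$ on $\tau$ satisfies $w(b)=\hat i([w],[b^*])$. So $[w]$ determines $w$, and $w$ is integral if $[w]$ is.
\end{proof}

\begin{lemma}\label{le_neighbourhood}
Let $\lambda$ be a non-separating oriented lamination on $X$. There are a non-separating oriented track $\tau$ and a neighbourhood $W$ of $\lambda$ in the bundle of directions with the following property. For all $Y$ close to $X$, every oriented lamination on $Y$ contained in $W$ is carried by $\tau$ and is non-separating.
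\end{lemma}
\begin{proof}
For small $\varepsilon$, the $\varepsilon$-neighbourhood $A$ of $\lambda$ in $X$ is foliated by short ties and collapses to a track $\tau$ \cite{PH}. The orientation of $\lambda$ is continuous, so $\tau$ is oriented. The set $S\setminus A$ is a deformation retract of $S\setminus\lambda$ and hence is connected. Since $\lambda$ is nowhere dense, we may also assume that $S\setminus A$ is $\frac14$-dense in $X$.

Let $W$ consist of the directions over the interior of $A$ that cross the ties positively. A lamination contained in $W$ is carried by $\tau$. Each of its complementary regions contains an ideal triangle, and hence a disc of radius $\frac12$. So each region meets the connected set $S\setminus A$, and there is only one region.
\end{proof}

\subsection{Calibrations}

\begin{definition}
A \textit{calibration} on $X$ is a $1$-Lipschitz function $u$ on the universal cover such that $u(\varphi z)=u(z)+c_u(\varphi)$ for all $\varphi\in\pi_1(S)$, where $c_u\in H^1(S,\R)$. We denote by $\lambda_u$ the set of unit vectors tangent to complete geodesics along whose lifts $u$ increases at unit speed.
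\end{definition}

Clearly $c_u(x)\le\|x\|_X$ for every calibration $u$ and every class $x$.

\begin{lemma}\label{le_calibration}
\begin{enumerate}
\item The set $\lambda_u$ is an oriented lamination, possibly empty.
\item Every oriented measured lamination $\mu$ satisfies $c_u([\mu])\le\ell_\mu$, with equality if and only if $\mu$ is supported in $\lambda_u$.
\item For every $x\in H_1(S,\R)$ there is a calibration with $c_u(x)=\|x\|_X$.
\item Let $u_n$ be calibrations on $X_n\to X$. After adding constants, a subsequence converges to a calibration $u$ on $X$. Along this subsequence, every neighbourhood of $\lambda_u$ eventually contains $\lambda_{u_n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The set is closed and invariant. Two distinct vectors of $\lambda_u$ at one point would give a broken geodesic along which $u$ increases at unit speed. This contradicts the Lipschitz bound.

(2) The increment of $u$ along the unit segment with a given initial vector is a continuous function, bounded above by $1$. Its integral against $\mu$ equals $c_u([\mu])$, because $u$ differs from a primitive of a smooth closed form by a function on $X$.

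(3) By the Hahn--Banach theorem there is a class $c$ with $c\le\|\cdot\|_X$ and $c(x)=\|x\|_X$. Fix a point $o$ of the cover and put $u(z)=\inf_\varphi\bigl(d(z,\varphi o)+c(\varphi)\bigr)$. The infimum is finite since $c(\varphi)\ge-d(o,\varphi o)$, and $c_u=c$.

(4) This follows from the Arzel\`a--Ascoli theorem, since increase at unit speed passes to limits.
\end{proof}

By (2) and (3), $\ell_\mu\ge\|[\mu]\|_X$ for all $\mu$. We call $\mu$ \textit{shortest} if equality holds. All shortest laminations of one class lie in a single $\lambda_u$, and every measured lamination supported in some $\lambda_u$ is shortest. In particular, any union of components of a shortest lamination is shortest.

\subsection{Collars}

The \textit{collar} of a simple closed geodesic $\alpha$ is its open neighbourhood of radius $r$, where $\sinh r\,\sinh(\ell_\alpha/2)=1$. It is an embedded annulus, and disjoint geodesics have disjoint collars. Any other simple closed geodesic meets the collar only in arcs that join its two boundary circles. As $\ell_\alpha\to0$, the radius tends to infinity and the length of each boundary circle tends to $2$. See \cite[Chapter 4]{Bus}.

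\begin{lemma}\label{le_collar}
If $\ell_\alpha$ is less than an absolute constant, then a shortest multicurve crosses $\alpha$ in at most one direction. If $\alpha$ is also separating, the multicurve does not cross it at all.
\end{lemma}
\begin{proof}
Suppose that two arcs cross the collar in opposite directions. They cut off a rectangle, and they enter its boundary with the same sign. Adding this boundary with the opposite sign removes length at least $4r$ and inserts length at most $5$. For small $\ell_\alpha$ this gives a shorter homologous cycle.
\end{proof}

\section{General results}\label{sec_general}

\subsection{Bounds valid for every surface}

\begin{proposition}\label{pr_bounds}
For every $X\in\T_g$ we have $L^2\ll N_X(L)\ll L^{2g}$.
\end{proposition}
\begin{proof}
Homologous minimal geodesics lie in one lamination, so a class contains at most $3g-3$ of them. This gives the upper bound.

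Fix a rational plane $P\subset H_1(S,\R)$ on which $\hat i$ is nondegenerate, and let $x\in P$ be a primitive integral class. A shortest multicurve in $x$ has a component $\gamma$ that is not $\hat i$-orthogonal to $P$. This component is minimal, and $\ell_\gamma\le\|x\|_X$. Since $\hat i([\gamma],x)=0$, it determines $x$ up to sign. This gives the lower bound.
\end{proof}

\subsection{The signed perimeter}

Let $\lambda$ be an oriented lamination and let $R$ be a component of $X\setminus\lambda$. The completion of $R$ is a hyperbolic surface with finitely many boundary geodesics and finitely many spikes. Give a boundary geodesic the sign $+$ if its orientation as a leaf agrees with the boundary orientation, and the sign $-$ otherwise. The two sides of a spike have opposite signs, because the orientation of $\lambda$ is continuous.

\begin{definition}
Cut off each spike of $R$ along a horocycle. The \textit{signed perimeter} $p_X(\lambda,R)$ is the signed sum of the lengths of the remaining boundary geodesics and geodesic segments. It does not depend on the horocycles.
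\end{definition}

A lamination is determined by the endpoints of its leaves in the boundary of $\pi_1(S)$. So the pair $(\lambda,R)$ has a realization on every $Y\in\T_g$, and $p_Y(\lambda,R)$ is a function on $\T_g$.

\begin{lemma}\label{le_zero}
If $u$ is a calibration on $X$, then $p_X(\lambda_u,R)=0$ for every $R$.
\end{lemma}
\begin{proof}
Cut the spikes along horocyclic arcs of length $t$. The boundary of the resulting compact surface is null-homologous, so the total increment of $u$ along it is zero. Each geodesic side contributes its signed length, and each horocyclic side contributes at most $t$ in absolute value. Let $t\to0$.
\end{proof}

\begin{lemma}\label{le_regular}
If an oriented lamination $\lambda$ separates $S$, then for every $R$ the function $Y\mapsto p_Y(\lambda,R)$ has no critical points.
\end{lemma}
\begin{proof}
We use Bonahon's theory of transverse cocycles \cite{Bon1,Bon2}. Extend $\lambda$ to a maximal lamination $\lambda'$. The shearing cocycle $Y\mapsto\sigma_Y$ is a real analytic diffeomorphism of $\T_g$ onto an open subset of the vector space of real transverse cocycles for $\lambda'$. The length on $Y$ of a cocycle $a$ equals $\omega(a,\sigma_Y)$, where the Thurston form $\omega$ is nondegenerate. Hence the length of a nonzero cocycle has no critical points. It remains to find a nonzero cocycle with length $\pm p_Y(\lambda,R)$.

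For an arc $\kappa$ from $\kappa^-$ to $\kappa^+$ that crosses $\lambda$ positively and has its endpoints off $\lambda$, put
\[ a(\kappa)=\mathbf 1_R(\kappa^+)-\mathbf 1_R(\kappa^-). \]
This extends by additivity to a transverse cocycle for $\lambda$, and hence for $\lambda'$. If $a$ were zero, the function $\mathbf 1_R$ on $S\setminus\lambda$ would extend to a locally constant function on $S$. This is impossible, since $R$ is not the only region.

The length of $a$ is computed by covering $\lambda$ with the rectangles of a train track neighbourhood. On a tie $\kappa$ of each rectangle, one integrates against $a$ the length $f$ of the leaf segment through a point. Extend $f$ to a H\"older function on $\kappa$ that vanishes at the endpoints. By the gap formula \cite{Bon2}, the integral equals
\[ \sum_d a(\kappa_d)\bigl(f(d^-)-f(d^+)\bigr). \]
Here $d$ runs over the components of $\kappa\setminus\lambda$, and $\kappa_d$ joins $\kappa^-$ to $d$. The set $\kappa\cap\lambda$ has Hausdorff dimension zero \cite{BS}, so $\sum_d(f(d^-)-f(d^+))=0$. The integral is therefore $\sum_{d\subset R}(f(d^-)-f(d^+))$.

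Summing over the rectangles gives the signed length of $\partial R$, up to an overall sign, with the two sides of each spike paired along the ties. The arcs of ties that cross a spike have lengths tending to zero along it. So the sum is $\pm p_Y(\lambda,R)$.
\end{proof}

\begin{definition}
Let $\E_g$ be the set of $X\in\T_g$ that admit a calibration $u$ for which $\lambda_u$ separates $S$.
\end{definition}

\begin{proposition}\label{pr_dimension}
The Hausdorff dimension of $\E_g$ is at most $6g-7$.
\end{proposition}
\begin{proof}
Identify $\partial\pi_1(S)$ with the circle at infinity of a fixed metric. For $Y\in\T_g$, let $\rho_Y$ be its normalized holonomy and let $\phi_Y\colon\partial\pi_1(S)\to\R P^1$ be the equivariant homeomorphism. We need two known facts.
\begin{itemize}
\item The point $\phi_Y(\xi)$ is real analytic in $Y$, with derivative continuous in $(Y,\xi)$. It is H\"older in $\xi$, locally uniformly in $Y$ \cite{Ahl}.
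\item The set $K\subset\partial\pi_1(S)$ of endpoints of lifts of simple complete geodesics is a countable union of sets of box dimension zero. Indeed, by \cite{BS}, the endpoints of the lifts that meet a given compact set can be covered by polynomially many in $n$ intervals of length exponentially small in $n$.
\end{itemize}

We write the signed perimeter explicitly. A closed boundary geodesic contributes its length with a sign. A cycle of infinite sides lifts to a chain of geodesics with ideal vertices $\xi_0,\dots,\xi_n$, where $n$ is even and $\xi_n=\varphi\xi_0$ for some $\varphi\in\pi_1(S)$. Choose vectors $v_j\in\R^2$ representing $\phi_Y(\xi_j)$, with $v_n=\pm\rho_Y(\varphi)v_0$. The cycle contributes
\[ \pm2\sum_{j=1}^n(-1)^j\log|\det(v_{j-1},v_j)|. \]
Thus $p_Y(\lambda,R)=F(Y,\boldsymbol\xi)$, where $\boldsymbol\xi$ is a finite tuple of points of $K$ and $F$ belongs to a countable list of functions. Each $F$ is defined whenever consecutive vertices are distinct. It is locally H\"older in $\boldsymbol\xi$, and $d_YF$ is continuous.

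By Lemmas \ref{le_zero} and \ref{le_regular}, for each $X\in\E_g$ there are $F$ and $\boldsymbol\xi$ with $F(X,\boldsymbol\xi)=0$ and $d_YF(X,\boldsymbol\xi)\ne0$. Near $(X,\boldsymbol\xi)$, the zero set of $F$ is a graph
\[ y_1=\psi(y_2,\dots,y_{6g-6},\boldsymbol\xi) \]
in suitable coordinates on $\T_g$, where $\psi$ is Lipschitz in the $y_j$ and H\"older in $\boldsymbol\xi$. Countably many such neighbourhoods suffice.

Let $\boldsymbol\xi$ range over a product of sets of box dimension zero. For small $t$, the projection of the graph to $\T_g$ then lies in the $t$-neighbourhood of $t^{-o(1)}$ uniformly Lipschitz hypersurfaces. So it has dimension at most $6g-7$. Countably many such projections cover $\E_g$.
\end{proof}

\subsection{Proof of Theorem \ref{th_structure}}

Let $X\notin\E_g$. Apply Lemma \ref{le_neighbourhood} to each $\lambda_u$, and use the compactness in Lemma \ref{le_calibration}(4). We obtain a connected neighbourhood $U$ of $X$ and non-separating oriented tracks $\tau_1,\dots,\tau_n$ with the following property. For each calibration $u$ on each $Y\in U$, the lamination $\lambda_u$ is non-separating and is carried by one of the $\tau_j$. In particular, $U\cap\E_g=\varnothing$. So $\E_g$ is closed, and Proposition \ref{pr_dimension} bounds its dimension.

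Two shortest laminations of the same class on $Y\in U$ lie in one $\lambda_u$, so one track $\tau_j$ carries both. By Lemma \ref{le_dual}, they have equal weights and hence coincide. This proves uniqueness in (1).

Let $C_j\subset H_1(S,\R)$ be the rational polyhedral cone of classes of weights on $\tau_j$. For $x\in C_j$, let $\mu_j(x)$ be the lamination of class $x$ carried by $\tau_j$. The sets
\[ A_j=\bigl\{(Y,x)\in U\times C_j \bigm| \ell_{\mu_j(x)}(Y)=\|x\|_Y\bigr\} \]
are closed in $U\times H_1(S,\R)$. By Lemma \ref{le_norm}, their union contains all pairs with rational $x$. So the $A_j$ cover $U\times H_1(S,\R)$, which proves existence in (1).

Take a finite set of curves $\delta$ that distinguishes measured laminations. Divide $H_1(S,\R)$ into relatively open cells by finitely many rational hyperplanes. We choose them so that each $C_j$ is a union of cells, and so that each function
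\[ x\longmapsto i(\mu_j(x),\delta)-i(\mu_l(x),\delta) \]
is positive, negative or zero throughout each cell of its domain. On a cell $\sigma\subset C_j\cap C_l$, the unoriented laminations $\mu_j(x)$ and $\mu_l(x)$ then agree everywhere or nowhere.

Suppose that $A_j$ and $A_l$ meet in $U\times\sigma$. By uniqueness, $\mu_j$ and $\mu_l$ agree at a point of $\sigma$, and hence on all of $\sigma$. So $A_j$ and $A_l$ have the same intersection with $U\times\sigma$. The connected set $U\times\sigma$ is thus covered by finitely many closed subsets, any two of which are equal or disjoint. It follows that $U\times\sigma\subset A_j$ for some $j$, and then $U\times\overline\sigma\subset A_j$.

Hence $\mu_Y=\mu_j$ on $\overline\sigma$ for all $Y\in U$, which proves (3). The closures of the cells of dimension $2g$ cover $H_1(S,\R)$. For such a cell, the image of $H_1(\tau_j,\Z)$ is a direct summand of full rank. This proves (2). \qed

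\section{\texorpdfstring{Case $X\notin\E_g$}{Case of a non-exceptional surface}}\label{sec_count}

In this section we fix $X\notin\E_g$ and prove Theorem \ref{th_main}. A class is \textit{totally irrational} if it lies in no rational hyperplane.

\subsection{Some facts about train tracks}

Given positive weights on an oriented track, replace each branch by a horizontally foliated rectangle whose width is the weight. Gluing the rectangles at the switches gives the \textit{band complex}. Each switch produces a cusp on its boundary, and from each cusp a leaf, called a \textit{separatrix}, enters the interior. A separatrix that ends at a cusp is a \textit{connection}.

\begin{lemma}\label{le_connections}
The pairs $(C,\tau)$ in Theorem \ref{th_structure} can be chosen so that $\tau$ is non-separating and, for every totally irrational $x\in C$, the weights are positive and the band complex has no connections.
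\end{lemma}
\begin{proof}
The tracks constructed above are non-separating. A weight that vanishes at a totally irrational class vanishes identically, and we delete all such branches. The remaining weights are positive in the interior of $C$.

For each pair of cusps, fix a path joining them in $S\setminus\tau$. Suppose that a totally irrational $x$ has a connection running along a train path $s$. Closing $s$ with the chosen path $a$ gives a loop $\delta$ that does not cross the foliation. Thus $\hat i(x,[\delta])=0$, and so $[\delta]=0$. In particular, $\hat i([\delta],[b^*])=0$ for every branch $b$, with $b^*$ as in Lemma \ref{le_dual}. All passages of $s$ along $b$ have the same direction. Their number is therefore bounded by the number of crossings of $a$ with $b^*$. So only finitely many paths $s$ occur.

The existence of a connection along a given path is expressed by finitely many rational linear equations and inequalities. Subdivide $C$ so that each of these finitely many connections is present everywhere or nowhere in the interior of each piece. If a piece has a connection, cut the band complex along it. We get a non-separating oriented track with two fewer switches that carries all laminations of the piece. By Lemma \ref{le_dual}, its homology again maps isomorphically to $H_1(S,\Z)$. We repeat the argument for the new track. The process stops because the number of switches decreases.
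\end{proof}

We fix such pairs from now on. For each of them, $H_1(S,\Z)$ is the $\hat i$-orthogonal direct sum of the groups $H_1(\theta,\Z)$ over the components $\theta$ of $\tau$. So $\hat i$ is nondegenerate on each summand, and a regular neighbourhood of $\theta$ has exactly one boundary circle. Denote its genus by $k_\theta\ge1$, and put
\[ V_\theta=H_1(\theta,\R),\qquad k(X)=\max k_\theta. \]
The maximum is taken over all components of all the chosen tracks. Let $D_\theta$ be the projection of $C$ to $V_\theta$. It is a polyhedral cone of full dimension $2k_\theta$. Unions of components of shortest laminations are shortest, so $\theta$ carries $\mu_X(y)$ for all $y\in D_\theta$.

An interval exchange with integer lengths permutes the unit subintervals. We call it \textit{cyclic} if this permutation is a single cycle.

\begin{lemma}\label{le_exchange}
Almost every point of $D_\theta$ lies in an open cone $O\subset D_\theta$ with the following property. There are a basis of $H_1(\theta,\Z)$, in which the points of $O$ have positive coordinates, and an irreducible permutation $\pi$ of $2k_\theta$ symbols with nondegenerate intersection form. An integral class $y\in O$ is the class of a minimal geodesic if and only if the exchange with permutation $\pi$, whose lengths are the coordinates of $y$, is cyclic.
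\end{lemma}
\begin{proof}
By Fubini's theorem, almost every point of $D_\theta$ is the projection of a totally irrational point of $C$. At such a point the band complex of $\theta$ is connected, is not an annulus, and has no connections. By Keane's criterion \cite{Kea}, its foliation is minimal. Indeed, a band complex is a finite union of minimal components and annuli of closed leaves, and these pieces are separated from each other by connections.

Let $I$ be a full cross-section of one rectangle. Slit the complex along each separatrix up to its first meeting with $I$. The slits are disjoint, so they do not change the homotopy type. Afterwards all cusps lie on $I$, and the complex consists of $I$ with bands attached. Their cores form a basis of $H_1(\theta,\Z)$, so there are $2k_\theta$ bands.

The first return map to $I$ exchanges these bands, and their widths are the coordinates of the class. The permutation is irreducible by minimality, and its intersection form is that of $V_\theta$. For all weights in a small conical neighbourhood, the slits follow the same paths and give the same basis and permutation. For integral $y$, the components of $\mu_X(y)$, counted with multiplicity, correspond to the cycles of unit subintervals.
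\end{proof}

\subsection{The count of interval exchanges}

All orbits of an integer exchange are periodic, and they are grouped into maximal bands of orbits with the same itinerary. We use the following equidistribution theorem.

\begin{theorem}[Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1,DGZZ2}]\label{th_DGZZ}
Let $\pi$ be an irreducible permutation of $2k$ symbols with nondegenerate intersection form. There is $p_\pi>0$ with the following property. For every bounded Jordan measurable set $\Omega\subset\R_{>0}^{2k}$, the number of integer vectors in $L\Omega$ whose exchange has exactly one maximal band is
\[ p_\pi\vol(\Omega)L^{2k}+o(L^{2k}). \]
\end{theorem}

The constant $p_\pi$ is the relative contribution of one-cylinder square-tiled surfaces to the volume of the corresponding component of the stratum $\mathcal H(2k-2)$. For $k=1$ the statement is trivial, with $p_\pi=1$.

\begin{corollary}\label{co_cyclic}
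The same formula holds for cyclic exchanges, with $p_\pi$ replaced by $p_\pi/\zeta(2k)$.
\end{corollary}
\begin{proof}
An exchange has a single band of width $m$ if and only if its length vector is $m$ times that of a cyclic exchange. Apply M\"obius inversion. The $m$-th term is $O((L/m)^{2k})$, so we may pass to the limit term by term.
\end{proof}

\subsection{Proof of Theorem \ref{th_main}}

Put $k=k(X)$. By uniqueness, minimal geodesics are in bijection with their classes. Denote the set of these classes by $\mathcal M$. A minimal geodesic is connected, so it is carried by a single component $\theta$. Hence
\[ \mathcal M\subset\bigcup_\theta D_\theta. \]
The subspaces $V_\theta$ of dimension less than $2k$, and the intersections of distinct subspaces $V_\theta$, contain $O(L^{2k-1})$ integral classes of norm $\le L$. We may ignore them.

For each subspace $V$ of dimension $2k$ in the list, let $D_V$ be the union of the cones $D_\theta$ with $V_\theta=V$. Normalize the volume on $V$ by its integer lattice. By Lemma \ref{le_exchange} and Corollary \ref{co_cyclic}, there is a locally constant function $q$ with values in $(0,1]$, defined on an open subset of full measure in $D_V$, such that
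\[ \#(\mathcal M\cap L\Omega)=q\vol(\Omega)L^{2k}+o(L^{2k}) \]
for all Jordan measurable sets $\Omega$ near any point of this subset.

Let $B$ be the unit ball of the stable norm. Up to a Jordan measurable remainder of volume less than $\varepsilon$, the set $B\cap D_V$ is a finite disjoint union of such sets $\Omega$. The remainder contributes at most $(\varepsilon+o(1))L^{2k}$. Letting $\varepsilon\to0$, we get
\[ \lim_{L\to\infty}\frac{N_X(L)}{L^{2k}}=\sum_V\int_{B\cap D_V}q\,d\vol>0. \]

It remains to prove the criterion for $k=1$. Suppose that the norm is additive over planes $V_1,\dots,V_g$, and let $x=\sum x_j$ be the class of a minimal geodesic $\gamma$. A calibration with $c_u(x)=\|x\|_X$ satisfies $c_u(x_j)=\|x_j\|_X$ for all $j$. Hence all $\mu_X(x_j)$ lie in $\lambda_u$, and their sum is $\gamma$ by uniqueness. So each $x_j$ is proportional to $x$, and $x$ lies in one of the planes. Thus $N_X(L)\ll L^2$ and $k=1$.

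Conversely, let $k=1$. Each pair $(C,\tau)$ gives an orthogonal splitting of $H_1(S,\R)$ into $g$ rational planes, and $\|x\|_X=\sum\|x_j\|_X$ for $x\in C$. We must show that all these splittings coincide. Any two cones are joined by a chain in which consecutive cones intersect in dimension at least $2g-1$. So it suffices to compare two such cones.

Choose a point $x$ of their intersection that lies in at most one rational hyperplane. For either splitting, at most one of the components $x_j$ lies on a rational line. For such a component, $\mu_X(x_j)$ consists of closed curves. For every other $j$, the lamination $\mu_X(x_j)$ lies in a one-holed torus and has irrational class. It therefore has exactly one non-closed minimal component, and this component has class $x_j$. The plane $V_j$ is the smallest rational subspace containing $x_j$.

Thus $\mu_X(x)$ determines at least $g-1$ planes that belong to both splittings. The last plane is their orthogonal complement, so the splittings coincide. \qed

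\section{Case of short geodesics}\label{sec_examples}

\subsection{Construction of the surfaces}

Fix $k\in\{1,\dots,g\}$. Choose disjoint separating curves, called \textit{necks}, that cut off from $S$ a subsurface $\Sigma$ of genus $k$ with one boundary circle and $g-k$ one-holed tori. If $k=g$, there are no necks and $\Sigma=S$. In the rest of this subsection we assume that $k\ge2$, and we put $m=2k-1$.

\begin{construction}
If $k=g$, take a regular ideal $2m$-gon. If $k<g$, take a regular ideal $2m$-gon with a cusp at its centre. The latter is the region of the upper half-plane above the semicircles joining consecutive integers, modulo $z\mapsto z+2m$. Glue opposite sides, matching their midpoints, to obtain an oriented surface $Z$.

Since $m$ is odd, the vertices form two cusps $P$ and $Q$, and $Z$ has genus $k-1$. The sides become arcs $e_1,\dots,e_m$ from $P$ to $Q$. Let $Z'$ be the compact surface obtained by cutting off each cusp along the horocycle of length $2$.
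\end{construction}

The horocycles at $P$ and $Q$ through the midpoints of the sides have equal lengths. The neighbourhoods that they bound have disjoint interiors and touch exactly at these midpoints. Therefore the arcs $e_j\cap Z'$ have a common length $D$, which is the least length of an arc between the boundary circles at $P$ and $Q$. There is $\eta>0$ such that every arc between these circles that is not homotopic to some $e_j$ has length at least $D+\eta$. Here homotopies may slide the endpoints along the boundary.

Choose a non-separating curve $\alpha\subset\Sigma$. For $X\in\T_g$, let $X'$ be the part of $\Sigma$ outside the collars of $\alpha$ and $\partial\Sigma$. It is homeomorphic to $Z'$, with the two sides of $\alpha$ corresponding to $P$ and $Q$. Fix an isotopy class of such homeomorphisms.

Let $U_\varepsilon$ be the interior of the set of $X$ for which $\alpha$ and the necks are shorter than $\varepsilon$ and this isotopy class contains a $(1+\varepsilon)$-bi-Lipschitz map. This set is nonempty: in Fenchel--Nielsen coordinates, replace the cusps of $Z$ by sufficiently short geodesics. We regard the $e_j$ as arcs in $X'$, and we close each of them across the collar of $\alpha$ to get a loop $\beta_j$. The classes $[\alpha],[\beta_1],\dots,[\beta_m]$ form a basis of $H_1(\Sigma,\Z)$.

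\begin{lemma}\label{le_arcs}
If $\varepsilon$ is small enough, then the following holds for all $X\in U_\varepsilon$ and all $n\in\Z$. Every shortest multicurve $\gamma$ in the class
\[ x_n=n[\alpha]+[\beta_1]+\dots+[\beta_m] \]
lies in $\Sigma$, and $\gamma\cap X'$ consists of $m$ arcs homotopic to $e_1,\dots,e_m$.
\end{lemma}
\begin{proof}
All implied constants below depend only on $Z$ and $g$. By Lemma \ref{le_collar}, $\gamma$ does not cross the necks. Its components outside the interior of $\Sigma$ have total class zero, so there are none. By the same lemma, $\gamma$ crosses the collar of $\alpha$ in exactly $m$ strands, counted with multiplicity, all in the same direction. Thus $\gamma\cap X'$ consists of $m$ arcs from the circle at $P$ to the circle at $Q$, and possibly of closed curves. Let $T$ be its total length.

We construct a competitor. Cut the $j$-th strand where it meets $\alpha$. Rotate each half around the collar, by less than a full turn, so that its outer endpoint becomes the corresponding endpoint of $e_j$. Rejoin the halves by the two paths that their inner endpoints trace along $\alpha$, and add $e_j$. Doing this for all $j$ gives a cycle $\gamma'$. Rotations are isometries of the collar, so
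\[ \ell_{\gamma'}\le\ell_\gamma-T+mD+O(\varepsilon), \]
where $\ell_{\gamma'}$ is the length of the cycle as constructed.

Each component of $\gamma'$ is homologous to $\beta_j$ plus a multiple of $\alpha$. Hence $[\gamma]-[\gamma']=s[\alpha]$ for some $s\in\Z$. The difference $\gamma-\gamma'$ is homologous to a cycle in $X'$ made of $\gamma\cap X'$, the reversed arcs $e_j$, and $2m$ boundary arcs of less than a full turn. This cycle has length $T+O(1)$. Since $X'$ is uniformly bi-Lipschitz to $Z'$, it follows that $|s|=O(1+T)$.

Now compare $\gamma$ with the homologous cycle $\gamma'+s\alpha$. We obtain
\[ T\le mD+O\bigl(\varepsilon(1+T)\bigr), \]
and so $T\le mD+O(\varepsilon)$. Each of the $m$ arcs has length at least $D-O(\varepsilon)$. For small $\varepsilon$ there is therefore no room for a closed component, and each arc is homotopic to some $e_j$. The classes $[\beta_j]$ are independent modulo $[\alpha]$, so each $e_j$ occurs exactly once.
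\end{proof}

\subsection{Proof of Theorem \ref{th_examples}}

By Theorem \ref{th_structure}(3), the function $k(X)$ is locally constant on the open dense set $\T_g\setminus\E_g$. It suffices to find one surface with $k(X)=k$.

Take $X\notin\E_g$ with short necks. If $k\ge2$, take it in the set $U_\varepsilon$ of Lemma \ref{le_arcs}. By Lemma \ref{le_collar}, no minimal geodesic crosses a neck. So the classes of minimal geodesics lie in finitely many subspaces of dimension at most $2k$, and $k(X)\le k$. This settles the case $k=1$.

Let $k\ge2$, and suppose that $k(X)<k$. Infinitely many of the classes $x_n$ lie in one cone $C$ of Section \ref{sec_count}. For these $n$, the multicurves $\gamma_n=\mu_X(x_n)$ are carried by one track. The regular neighbourhoods of its components have one boundary circle each and genus between $1$ and $k-1$. Realize them as subsurfaces with geodesic boundary. Their union contains these $\gamma_n$.

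Let $\delta$ be any of their boundary geodesics. By Lemma \ref{le_arcs}, the distinct multicurves $\gamma_n$ fall into finitely many orbits of the Dehn twist $T_\alpha$. So there is a curve $\gamma$ that crosses $\alpha$ and satisfies $i(T_\alpha^j\gamma,\delta)=0$ for infinitely many $j$. The standard inequality \cite[Chapter 3]{FM}
\[ i(T_\alpha^j\gamma,\delta)\ge|j|\,i(\alpha,\gamma)\,i(\alpha,\delta)-i(\gamma,\delta) \]
gives $i(\alpha,\delta)=0$.

Thus the connected set $\alpha\cup\gamma_n$ misses all the boundary geodesics and lies in one of the subsurfaces. By Lemma \ref{le_arcs}, the loops in $\alpha\cup\gamma_n$ generate $H_1(\Sigma,\Z)$, which has rank $2k$. The homology of the subsurface has rank at most $2k-2$. This contradiction shows that $k(X)=k$. \qed

\end{document}
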